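\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\bM{\bar{M}}
\def\tO{\tilde{O}}
\def\QQ{{\mathbb Q}}
\def\BB{{\bf B}}
\DeclareMathOperator{\mult}{mult}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[Moving Divisors of Small Slope]
{Moving Divisors of Small Slope \\ on the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By bounding multiplicities of divisors along subvarieties of $M_g$ we show that
the effective slope of $\bM_g$ is asymptotically attained by divisors whose stable
base locus in $M_g$ has codimension at least $g/(\log g)^C$. The codimension is
optimal up to the logarithmic factor.
\end{abstract}
\maketitle

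\section{Introduction}
The slope of a divisor class $a\lambda-\sum b_i\delta_i$ on $\bM_g$, with
$a,b_i>0$, is the ratio $a/\min b_i$. Its infimum over effective divisors is the
effective slope $s(g)$. Its infimum over divisors whose stable base locus has
codimension at least $2$ is the moving slope $\sigma(g)$.

Farkas \cite{Far} proved that $\sigma(g)<6+16/(g-1)$ for odd $g$. For even $g$,
van der Geer and Kouvidakis \cite{GK} obtained $\sigma(g)\leq 6+18/(g+2)$ from a
Hurwitz correspondence. They also asked for a description of the base locus of
their divisor, which contains the codimension $2$ locus of curves of gonality
$g/2$. Chen, Farkas and Morrison \cite{CFM} asked whether $s(g)$ and $\sigma(g)$
have the same lower limit. Recently Bakker and Grushevsky \cite[Thm.\ 1.1]{BG}
showed that $s(g)$ lies between two positive multiples of $(\log g)^{-2}$. Their
divisors come from a volume estimate, which does not locate the base locus.

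In this paper we bound the slope and the base locus at the same time. Write $\BB$
for the stable base locus and put
$$
\sigma_k(g)=\inf\{s\in\QQ : \BB(s\lambda-\delta)\cap M_g
\text{ has codimension $>k$ in $M_g$}\}.
$$
Adding or removing boundary components shows that $\sigma_0=s$ and
$\sigma_1=\sigma$. We prove in Theorem \ref{th:slope} that there is an absolute
constant $C$ with
$$
s(g)\leq \sigma_k(g)\leq s(g)+\frac{k\,(\log g)^C}{g}
$$
for all $g\geq 3$ and all $k\geq 1$. It follows that
$$
\sigma_k(g)=(1+o(1))\,s(g)\asymp (\log g)^{-2}
\qquad\text{uniformly for } k\leq g/(\log g)^{C+3}.
$$
This range is optimal up to the power of $\log g$, because the hyperelliptic locus
forces $\sigma_k(g)\geq 8+4/g$ for $k\geq g-2$. We know of no earlier upper bound
below $6$ for any $k\geq 2$. We do not settle the range between $g/(\log g)^{C+3}$
and $g-2$, and we have not optimized $C$.

Differentiating a divisor lowers its multiplicity at a point by one and adds
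$(12\lambda-\delta)/(g-1)$ to its class. This already handles $k=1$. Most of the
paper is occupied by the estimate needed for larger $k$ (Theorem \ref{th:mult}): a
nonzero section of $\lambda^a$ has multiplicity at most $ak(\log g)^C$ along
\emph{every} subvariety $Z\subset M_g$ of codimension $k\leq g/(\log g)^C$. To
prove it we take the surface $X$ at which the Hodge norm of the section is largest.
We construct a family of surfaces close to $X$ that carries all the rational
homology of $M_g$ in degree $2k$. Since the class of $Z$ is nonzero, $Z$ meets this
family, and Jensen's formula then bounds the multiplicity.

Several ingredients have antecedents. Differentiation was used to move divisors in
\cite{EKL}, and to bound the moving slope of $\mathcal A_g$ in \cite{GIMS}.
Positivity of Chern forms of the Hodge bundle is the method of \cite{KS}. Working at
the maximum of the norm is classical for Siegel modular forms, and Lemma
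\ref{le:thick} is a variant of the plumbing argument of \cite[\S 3]{BG}. Thick
surfaces were counted by triangulations in \cite{FKM} and compared by simultaneous
local moves in \cite{RT}. The routing method of Section \ref{sec:link} comes from
\cite{BFU}. Section \ref{sec:simplify} combines the Eilenberg swindle with ideas from
quantitative filling problems, cf.\ \cite{FH,MW}.

We work over $\mathbb C$ with $g\geq 3$. Moduli spaces are stacks, and
multiplicities are computed on Kuranishi spaces. The class $s\lambda-\delta$ is ample
for $s>11$ by \cite{CH}, and we put $\kappa=12\lambda-\delta$. Implied constants are
absolute unless stated otherwise, and $\tO(x)$ denotes a quantity bounded by
$x(\log g)^{O(1)}$. From Section \ref{sec:expander} to Section \ref{sec:mult} the
genus is assumed to be large.

\section{Differentiating a Divisor}

\begin{proposition}\label{pr:diff}
Let $D$ be an effective divisor on $\bM_g$ with multiplicity $\mu$ at $x\in M_g$.
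Then $x\notin \BB(D+\tau\kappa)$ for every rational $\tau>\mu/(g-1)$.
\end{proposition}
\begin{proof}
Put $n=3g-3$, let $\pi:\bM_{g,n}\to\bM_g$ be the forgetful map, and let $T_n$ be the
logarithmic tangent bundle of $\bM_{g,n}$. The map $\pi_i$ forgetting the $i$-th
point is the universal curve over $\bM_{g,n-1}$, so we have an exact sequence
$$
0\to\psi_i^{-1}\to T_n\to\pi_i^*T_{n-1}\to 0 .
$$
The dual of $T_{n-1}$ is $\pi_{i*}\,\omega_{\pi_i}^{2}(\sum_{j\neq i}p_j)$.
Evaluation therefore gives a map $\psi_i^{-2}\to\pi_i^*T_{n-1}$. Pulling back the
sequence we obtain an extension $W_i$ of $\psi_i^{-2}$ by $\psi_i^{-1}$, together
with a map $W_i\to T_n$. Since $\psi_i$ is nef, so is $W_i\otimes\psi_i^2$.

Let $y=(X,p_1,\ldots,p_n)$ be a general point of $\pi^{-1}(x)$. The image of
$(W_i)_y$ in $T_xM_g=H^0(X,2K_X)^{\vee}$ is spanned by evaluation at $p_i$, and these
$n$ functionals form a basis. Let $f$ be a local equation of $\pi^*D$. Then there are
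local sections $\xi_i$ of $W_i$ and integers $a_i\geq 0$ with $\sum a_i=\mu$ such that
$\xi_1^{a_1}\cdots\xi_n^{a_n}f$ does not vanish at $y$.

Let $I_j$ be the ideal generated by all $\eta_1\cdots\eta_r f$ with $0\leq r\leq j$,
where each $\eta_l$ is a local section of some $W_i$ and at most $a_i$ of them are
taken from $W_i$. Put $I_{-1}=0$. By the Leibniz rule $I_j$ is independent of $f$,
and $\eta_1\cdots\eta_jf$ is $\mathcal O$-linear modulo $I_{j-1}$ in $f$ and in each
$\eta_l$. So $I_j/I_{j-1}$ is a quotient of a direct sum of bundles
$\mathcal O(-\pi^*D)\otimes\bigotimes W_i^{\otimes b_i}$ with $b_i\leq a_i$. All these
bundles become nef after twisting by $L=\pi^*D+2\sum a_i\psi_i$.

Let $E$ be the exceptional divisor of the blow-up of $I_\mu$. We claim that $L-E$ is
nef. Given a smooth complete curve mapping to the blow-up, take the least $j$ for
which the pull back of $I_j$ maps nontrivially to $\mathcal O(-E)$ on that curve. This
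map factors through the pull back of $I_j/I_{j-1}$. Hence $L-E$ receives a nonzero map
from a nef bundle on the curve, and has nonnegative degree there.

Fix an ample class $H$ on $\bM_{g,n}$ and a rational $\epsilon>0$. As $I_\mu$ is
trivial at $y$, the claim gives an effective $\QQ$-divisor $D_1\sim L+\epsilon H$
missing $y$. The fibre $\pi^{-1}(x)$ is irreducible of dimension $n$. So for general
effective $H_i\sim\psi_i+\epsilon H$ the effective divisor $\pi_*(D_1H_1\cdots H_n)$
misses $x$. By the dilaton equation $\pi_*(\psi_1\cdots\psi_n)$ is a positive integer
$d$, and $\pi_*(\psi_i\cdot\psi_1\cdots\psi_n)=d\kappa/(2g-2)$. The class of our
divisor is therefore $d\,(D+\mu\kappa/(g-1))+O(\epsilon)$. Since $\kappa$ is ample,
the proposition follows.
\end{proof}

\section{The Class of a Subvariety}

\begin{proposition}\label{pr:class}
An irreducible closed subvariety $Z\subset M_g$ of codimension $k\leq g-3$ has
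nonzero class in $H^{2k}(M_g,\QQ)$.
\end{proposition}
\begin{proof}
Otherwise the class of the closure $\bar Z$ is a sum of Gysin images from the
normalized boundary divisors \cite[8.2.8]{De}. The class $\lambda_g\lambda_{g-1}$
vanishes on each of these, cf.\ \cite{Fab}. So it suffices to show that
$\bar Z\cdot\lambda_g\lambda_{g-1}\kappa^{g-2-k}>0$. This number is the integral over
$Z$ of $c_g\wedge c_{g-1}\wedge\eta^{g-2-k}$, where the $c_i$ are the Chern forms of
the Hodge metric and $\eta$ is a Fubini--Study form in the class $\kappa$; see
\cite{Mum} and \cite[\S 5]{Kol}.

Let $X$ be a general point of $Z$. It is not hyperelliptic, since $k<g-2$. Take an
orthonormal basis $\omega_1,\ldots,\omega_g$ of $H^0(K_X)$, and regard quadratic
differentials as cotangent vectors to $M_g$. Up to a positive factor the curvature
matrix has entries
$\sqrt{-1}\sum_l(\omega_i\omega_l)\wedge\overline{(\omega_j\omega_l)}$.
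By Wick's formula its principal minor with index set $I$ is the expectation of
$$
\bigwedge_{i\in I}\sqrt{-1}\,(\alpha\omega_i)\wedge\overline{(\alpha\omega_i)},
$$
where $\alpha$ is a standard Gaussian vector in $H^0(K_X)$. Thus $c_g\wedge c_{g-1}$
is an average, over pairs $(\alpha,\alpha')$, of sums of decomposable positive forms.
The integrand is therefore nonnegative. It is positive at $X$ if for some pair the
space $W=\alpha H^0(K_X)+\alpha'H^0(K_X)$ has dimension $2g-1$ and meets the conormal
space $N$ of $Z$ only in zero.

Let $D$ be a general effective divisor of degree $g-2$ on $X$. By the general position
theorem $|K_X-D|$ is a pencil without base points. Let $\alpha,\alpha'$ span it. The
base point free pencil trick gives $\dim W=2g-h^0(D)=2g-1$. All elements of $W$ vanish
on $D$. No nonzero element of $N$ does, since $\dim N\leq g-2$ and $D$ is general.
\end{proof}

\section{The Maximum of the Hodge Norm}
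The Bergman measure of a compact Riemann surface $X$ is $\beta=\sum|\omega_i|^2$,
where the $\omega_i$ form an orthonormal basis of $H^0(K_X)$. It has total mass $g$.
On an open subset it is bounded by the Bergman measure of that subset.

\begin{lemma}\label{le:frame}
Let $\nu$ be a Beltrami coefficient on $X$ with $|\nu|\leq 1$, supported in
$\Omega\subset X$. For $|z|<1$ let $X_z$ be the surface defined by $z\nu$. Then
$\lambda$ has a holomorphic frame ${\bf e}$ over this disc with
$$
0\leq-\log\|{\bf e}(z)\|^2\leq\beta(\Omega)\,|z|^2/(1-|z|)^3 .
$$
\end{lemma}
\begin{proof}
The Hodge form is positive on $H^{1,0}(X_z)$ and negative on $H^{0,1}(X)$. So
$H^{1,0}(X_z)$ is the graph of a map $T:H^{1,0}(X)\to H^{0,1}(X)$ that depends
holomorphically on $z$. Write the holomorphic form on $X_z$ lying over $\omega$ as
$\omega+T\omega+du$. With $\phi=\omega+\partial u$ we have
$z\nu\phi=T\omega+\bar\partial u$. Both sums are orthogonal, and
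$\|\partial u\|=\|\bar\partial u\|$. Hence
$$
\|T\omega\|^2+\|\partial u\|^2=\|z\nu\phi\|^2\leq|z|^2(\|\omega\|^2+\|\partial u\|^2),
$$
which gives $\|T\|\leq|z|$. We also get
$\|z\nu\phi\|\leq|z|\,(\|\omega\|_{L^2(\Omega)}+\|z\nu\phi\|)$, and so
${\rm tr}\,T^*T\leq\beta(\Omega)|z|^2/(1-|z|)^2$. Let ${\bf e}$ be the wedge product
of the forms lying over the $\omega_i$. Then $\|{\bf e}\|^2=\det(1-T^*T)$, and
$-\log(1-x)\leq x/(1-|z|)$ for $0\leq x\leq |z|^2$.
\end{proof}

\begin{lemma}\label{le:jensen}
Let $F\neq 0$ be a section of $\lambda^a$, with $a>0$, whose Hodge norm attains its
maximum over $M_g$ at $X$. If there is a $K$-quasiconformal homeomorphism $X\to Y$
that is conformal outside $\Omega$, then $\mult_YF\leq a\,\beta(\Omega)(K+1)^4$.
\end{lemma}
\begin{proof}
We may assume $K>1$. Then $Y=X_r$ in a disc as in Lemma \ref{le:frame}, with
$r=(K-1)/(K+1)$. Write $F=f{\bf e}^a$ and put $R=K/(K+1)$. Maximality gives
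$\log|f(z)|\leq\log|f(0)|+a\beta(\Omega)(K+1)^3$ for $|z|=R$. By Jensen's formula
${\rm ord}_r(f)\log(R/r)\leq a\beta(\Omega)(K+1)^3$. Finally,
$\log(R/r)\geq 1/(K+1)$ and $\mult_YF\leq{\rm ord}_r(f)$.
\end{proof}

\begin{lemma}\label{le:thick}
Let $F\neq 0$ be a section of $\lambda^a$ on $\bM_g$, with $a>0$, that vanishes to
order at least $a/24$ along the boundary. Then $\|F\|$ attains its maximum at some
$X\in M_g$, and the hyperbolic systole of $X$ is at least an absolute constant
$\epsilon_0>0$.
\end{lemma}
\begin{proof}
The Hodge metric has logarithmic growth, so $\|F\|$ tends to zero at the boundary and
the maximum is attained. Suppose that $X$ contains an essential annulus
$\{e^{-y_0}<|z|<1\}$ with $y_0>3$. Consider the corresponding plumbing family $zw=q$
over $|q|<1$, and write $q=e^{-\zeta}$ and $y={\rm Re}\,\zeta$.

For $y\geq 3$ the vector $\partial/\partial\zeta$ is represented by a Beltrami
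coefficient of modulus $1/(2y-4)$ supported in $\Omega=\{e^{1-y}<|z|<e^{-1}\}$. The
orthogonal basis $z^{j}dz/z$ on the annulus $\{e^{-y}<|z|<1\}$ shows that
$\beta(\Omega)\leq\sum_{j\in\mathbb Z}e^{-2|j|}<2$. By the second order term of Lemma
\ref{le:frame}, the Laplacian in $\zeta$ of $\log\|F\|^2$ is at least $-2a/(y-2)^2$.
Hence
$$
v=\log\|F\|^2+ay/12-2a\log(y-2)
$$
is subharmonic on the half cylinder $y\geq 3$. The vanishing of $F$ gives
$v\leq O(\log y)$, with a constant depending on $F$ and the family. So $v$ is bounded
by its maximum on $y=3$. Evaluating at $X$ we find $y_0-3\leq 24\log(y_0-2)$. This
bounds $y_0$, and the collar lemma finishes the proof.
\end{proof}

\section{Short Handles in Ribbon Graphs}
Ribbon graphs may have loops and multiple edges. The genus of a ribbon graph is half
the rank of the intersection form on its first homology. Deleting an edge lowers the
genus by at most one. A \emph{handle} is a connected subgraph of genus $1$ and first
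Betti number $2$.

\begin{lemma}\label{le:handles}
Let $\epsilon>0$ and $e\geq 2$. A ribbon graph with at most $e$ edges, valences at most
$9$ and genus at least $\epsilon e$ contains at least $ce/\log e$ vertex-disjoint
handles, each with at most $c^{-1}\log e$ edges. Here $c>0$ depends only on $\epsilon$.
\end{lemma}
\begin{proof}
In this proof constants depend on $\epsilon$. We first check that a subgraph with Betti
number at least $\epsilon e/4$ has a cycle of length $O(\log e)$. Repeatedly remove
vertices of valence at most $1$, and paths of length $>4/\epsilon$ whose inner vertices
have valence $2$. Fewer than $\epsilon e/4$ paths are removed, and each lowers the Betti
number by at most one. So something remains, and in it balls grow exponentially until
they contain a cycle.

Now take a subgraph of genus at least $\epsilon e/2$. Choose a short cycle, delete one of
its edges, and repeat until the Betti number is less than $\epsilon e/4$. The chosen
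cycles span a subspace of codimension less than $\epsilon e/4$ in a space whose
intersection form has rank at least $\epsilon e$. So two of them have nonzero
intersection number. In their union, a spanning tree together with two suitable edges is
a handle. Deleting the vertices of this handle lowers the genus by $O(\log e)$. Starting
from the whole graph we can therefore do this at least $ce/\log e$ times.
\end{proof}

\section{Moving the Maximum to an Expander}\label{sec:expander}
Let $X$ have systole at least $\epsilon_0$. A Delaunay triangulation of a maximal
$\epsilon_1$-separated set, for a small absolute $\epsilon_1$, is simplicial and has at
most $C_0g$ triangles. Replacing these by unit equilateral triangles gives a surface
$X^{\Delta}$ that is $O(1)$-bi-Lipschitz to $X$. Each triangle of $X$ has Bergman
measure $O(1)$, by comparison with an embedded disc.

The dual graph $\Gamma$ of a triangulation is a trivalent ribbon graph. We call a
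triangulation of genus $g$ \emph{$A$-expanding} if $\Gamma$ has a connected subgraph
$\Gamma_0$ of genus at least $g/A$ with the following expansion property: every set $W$
of at most half the vertices of $\Gamma_0$ is joined to the other vertices by at least
$|W|/(\log g)^2$ edges of $\Gamma_0$.

\begin{lemma}\label{le:count}
For $1\leq A\leq g$, at most $C_1^g(g/A)^{2g}$ triangulations of genus $g$ with at most
$C_0g$ triangles fail to be $A$-expanding. Here $C_1$ is independent of $A$.
\end{lemma}
\begin{proof}
As long as a component of the graph has a set $W$ violating the expansion property, cut
the edges leaving $W$. A vertex lies in such a set at most $\log_2(C_0g)$ times, so
$O(g/\log g)$ edges are cut. Let the final components have $n_i$ vertices and genus
$g_i$. Then $\sum g_i\leq g$, and $g_i<g/A$ if the triangulation is not $A$-expanding.

A component is determined by three data. The first is a plane spanning tree with its free
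half-edges. The second is a set of $2g_i$ further edges which with the tree form a ribbon
graph of genus $g_i$ with one face. The third is a noncrossing partial matching of the
remaining half-edges in that face. This gives at most $e^{O(n_i)}(4g_i)^{2g_i}$
possibilities. There are $e^{O(g)}$ choices for the sequences $n_i$ and $g_i$, and
$e^{O(g)}$ ways to restore the edges that were cut. Since
$\prod(4g_i)^{2g_i}\leq(4g/A)^{2g}$, the lemma follows.
\end{proof}

\begin{proposition}\label{pr:base}
There is an absolute constant $A$ with the following property. For every section
$F_0\neq 0$ of $\lambda^a$ on $\bM_g$, with $a>0$, there are $p\geq 1$ and a section
$F\neq 0$ of $\lambda^{2ap}$, divisible by $F_0^p$, such that $\|F\|$ attains its maximum
at a surface $X$ of systole at least $\epsilon_0$ whose triangulation is $A$-expanding.
\end{proposition}
\begin{proof}
Put $d=3g-3$. By \cite{ST} the Weil--Petersson volume satisfies
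$\kappa^d/d!\geq c^gg^{2g}$ with $c>0$ absolute. So
$h^0(m\kappa)\geq(c^gg^{2g}-o(1))m^d$ for sufficiently divisible $m\to\infty$. Let $\rho$
be a positive integer. Requiring multiplicity at least $m\rho g$ at one point imposes at
most
$$
\binom{m\rho g+d-1}{d}\leq\bigl((3\rho)^{3g}+o(1)\bigr)m^d
$$
linear conditions. Choose $A\geq 1$ with $C_1(3\rho)^3<cA^2$. For suitable $m$ with
$12m=ap$ there is then a section $F_1\neq 0$ of $m\kappa$ with multiplicity at least
$m\rho g$ at all the equilateral surfaces counted in Lemma \ref{le:count}.

The product $F=F_0^pF_1$ is a section of $\lambda^{24m}$ that vanishes to order at least
$m$ on the boundary. Let $X$ be given by Lemma \ref{le:thick}. By Lemma \ref{le:jensen}
the multiplicity of $F$ at $X^{\Delta}$ is at most $C_2mg$, where $C_2$ does not depend
on $\rho$ or $A$. If we started with $\rho>C_2$, then $X^{\Delta}$ must be $A$-expanding.
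\end{proof}

From now on $X$ is such a surface and $\Gamma_0\subset\Gamma$ are as above.

\section{Linking Handles}\label{sec:link}
From here on we put $m=\lceil(\log g)^3\rceil$.

\begin{lemma}\label{le:link}
There is a set of at least $g/\tO(1)$ disjoint handles in $\Gamma$, each with $O(\log g)$
edges, with the following property. For every partition of the set into groups of at most
$m$ handles there are pairwise vertex-disjoint connected subgraphs of $\Gamma$, one for
each group, each containing the handles of its group and having $\tO(1)$ vertices.
\end{lemma}
\begin{proof}
By Lemma \ref{le:handles} the graph $\Gamma_0$ has at least $cg/\log g$ disjoint short
handles. Choose a vertex in each. Consider the random walk on $\Gamma_0$ that traverses
each incident edge with probability $1/6$ and otherwise stays put. Its transition matrix
is symmetric. By Cheeger's inequality there is $\ell=\tO(1)$ such that all $\ell$-step
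transition probabilities are at least $1/(2N)$, where $N$ is the number of vertices.

For a handle $\tau$ let $W_\tau$ be the union of $\tau$ and an $\ell$-step walk from its
chosen vertex. Let $q(\tau,\tau')$ be the probability that independent $W_\tau$ and
$W_{\tau'}$ meet. By symmetry of the transition matrix, the expected number of sets
$W_{\tau'}$ containing a given vertex is at most $\ell+2$. Hence
$\sum_{\tau'\neq\tau}q(\tau,\tau')\leq L$ for some $L=\tO(1)$ with $L\geq 1$.

Select each handle independently with probability $1/(64mL)$. Discard a selected $\tau$ if
the sum of $q(\tau,\tau')$ over the other selected $\tau'$ exceeds $1/(32m)$. By Markov's
inequality a selected handle survives with probability at least $1/2$. So for some outcome
at least a fraction $1/(128mL)$ of the handles survive. These form our set.

Now let a partition be given. Independently for each group, choose a uniformly random vertex
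of $\Gamma_0$, and join each handle of the group to it by an $\ell$-step walk conditioned to
end there. The law of each such walk has density at most $2$ with respect to the free walk.
So for a fixed group, the probabilities that its subgraph meets those of the other groups
add up to at most $4m/(32m)=1/8$. The event that two given subgraphs meet is independent of
the collection of all such events involving neither of them. The remaining events have total
probability at most $1/4$. By the asymmetric local lemma \cite[Ch.\ 19]{MR}, with positive
probability no two subgraphs meet.
\end{proof}

\section{Planar Pieces}
Surfaces are oriented and carry path metrics, and homeomorphisms preserve the orientation. A
\emph{planar piece of size $n$}, for $n\geq 2$, is a compact connected surface of genus $0$
with nonempty boundary that is $n$-bi-Lipschitz to a surface glued from at most $n$ unit
equilateral triangles. It is \emph{small} if $n=\tO(1)$.

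\begin{lemma}\label{le:planar}
Let $Q$ and $Q'$ be planar pieces of size $n$. Every homeomorphism
$\partial Q\to\partial Q'$ that changes arc length by a factor at most $n$ extends to an
$n^{O(1)}$-bi-Lipschitz homeomorphism $Q\to Q'$.
\end{lemma}
\begin{proof}
All maps in this proof are $n^{O(1)}$-bi-Lipschitz. A reparametrization of a boundary circle
extends over a collar by linear interpolation. So it suffices to number the boundary circles
$0,\ldots,r$ and to map $Q$, respecting the numbering, to a model that depends only on $n$
and $r$.

We may assume that $Q$ is triangulated, and simplicial after subdividing twice. Attach to
each boundary circle a triangulated annulus whose other boundary has three edges. This uses
$O(n)$ triangles, and the annuli can be pushed back into a collar. We now have a simplicial
sphere minus $r+1$ triangles with disjoint closures. By \cite{FPP} a plane triangulation with
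$v$ vertices has a straight-line drawing on a $(2v-4)\times(v-2)$ integer grid. We use circle
$0$ as the outer face. Every triangle of the drawing has area at least $1/2$ and sides $O(n)$,
so the piecewise affine map has polynomial distortion.

The image is a triangle with $r$ triangular holes. The widths of the holes and the distances
between the boundary components are at least $n^{-O(1)}$. By radial maps we turn it into the
unit square with $r$ round holes of radius $n^{-c}$. Here $c$ is an absolute constant which we
may take as large as we like, and we can arrange that the $x$-coordinates of the centres are
separated by much more than $n^{-c}$. A shear $(x,y)\mapsto(x,\phi_x(y))$, supported in
disjoint vertical strips and equal to a translation near each hole, moves the $i$-th centre to
height $i/(r+1)$. A similar horizontal shear moves it to $(1/2,\,i/(r+1))$. This is the model.
\end{proof}

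\section{Attaching a Surface}
Fix $P$ handles $\tau_1,\ldots,\tau_P$ from the set in Lemma \ref{le:link}. The triangles of
$X^{\Delta}$ corresponding to the vertices of $\tau_i$, glued along the edges of $\tau_i$ only,
form a torus with one boundary circle. The triangles outside these $P$ tori are called
\emph{outer triangles}. A \emph{tube} is a flat cylinder of unit height and circumference.

Let $S$ be a compact piecewise flat surface without closed components. Assume that its $n(S)$
boundary circles have lengths between $1/\tO(1)$ and $\tO(1)$, and that $n(S)+|\chi(S)|\leq P$.
We construct a closed surface $X[S]$ in three steps.
\begin{enumerate}
\item Add $P-(n(S)-\chi(S))/2$ tubes to $S$. The result has $2P+\chi(S)\leq 3P$ boundary circles.
\item Assign each of these circles to a handle, at most $m$ to each. The number assigned to a
handle is its \emph{load}.
\item Replace the $i$-th torus by a small planar piece $R_i$. One boundary circle of $R_i$ takes
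the place of the boundary of the torus. The others are glued isometrically to the circles
assigned to $\tau_i$.
\end{enumerate}
The surface $X[S]$ is connected and has genus $g$, as its Euler characteristic shows.

For two such surfaces, or $X^{\Delta}$ itself, we write $Y\approx Y'$ if there is an
$\tO(1)$-bi-Lipschitz homeomorphism $Y\to Y'$ that is the identity on all but $\tO(P)$ outer
triangles. We shall compose only a bounded number of these relations.

\begin{lemma}\label{le:choices}
Up to $\approx$, the surface $X[S]$ is independent of the choices and is unchanged if $S$ is
replaced by an $\tO(1)$-bi-Lipschitz surface. Moreover $X[\emptyset]\approx X^{\Delta}$.
\end{lemma}
\begin{proof}
Each torus is a small pair of pants with a tube attached, up to $\tO(1)$ distortion. So by Lemma
\ref{le:planar} only the independence of the assignment needs proof.

Partition the handles into groups of at most $m$ and take the subgraphs of Lemma \ref{le:link}.
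In the subgraph of a group, contract the handles and choose a spanning tree. The pieces $R_i$ of
the group and the outer triangles of this tree, glued along the tree, form a small planar piece.
The pieces of different groups have disjoint interiors. By Lemma \ref{le:planar} we may therefore
redistribute the circles arbitrarily within all groups at once, by a single relation $\approx$.

At least $P/2$ handles have load at most $6$. Group each handle of load $l\geq 7$ with
$\lceil l/12\rceil\leq l/6$ of these. This is possible because the loads add up to at most $3P$.
After one redistribution all loads are at most $18$. Given two assignments with this property,
form the multigraph with an edge from the old to the new handle of each circle that must move. Its
valences are at most $36$, so it is a union of $71$ matchings. Each matching takes one
redistribution, and the loads never exceed $36$.
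\end{proof}

\begin{lemma}\label{le:absorb}
Let $Q_j\subset S$ be disjoint small planar pieces with at most $m/18$ boundary circles each.
Suppose that every boundary circle of $Q_j$ is either a component of $\partial S$ or disjoint from
$\partial S$, and that for each $j$ at least one is of the first kind. Let $S'$ be the closure of
$S\setminus\bigcup Q_j$, and assume $n(S')+|\chi(S')|\leq P$. Then $X[S]\approx X[S']$.
\end{lemma}
\begin{proof}
Take an assignment with loads at most $18$. For each $j$ choose one circle of
$\partial Q_j\cap\partial S$, and merge $Q_j$ along this circle with the piece $R_i$ glued to it.
The enlarged pieces are small and planar, with load at most $m$. Along each other circle of
$\partial Q_j\cap\partial S$ two enlarged pieces, possibly equal, are glued together, and we regard
a collar of that circle as a tube. This presents $X[S]$ as a surface $X[S']$. The number of tubes is
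correct because the genus is $g$.
\end{proof}

In this situation we say that the pieces $Q_j$ are \emph{absorbed}.

\section{Simplifying a Ribbon Graph}\label{sec:simplify}
A ribbon graph $M$ is the $1$-skeleton of a cell decomposition of a closed surface. We call it
\emph{tame} if its valences are $O(1)$ and its faces have length $O((\log g)^2)$. Let $S(M)$ be its
thickening, with a disc of bounded size for each vertex and a unit square for each edge. The
boundary circles of $S(M)$ correspond to the faces. We put $X[M]=X[S(M)]$ and write $\bar M$ for
the mirror image of $M$. Consider three operations:
\begin{enumerate}
\item[(a)] contract disjoint trees of bounded size;
\item[(b)] delete the edges dual to disjoint trees with $O((\log g)^2)$ vertices in the dual graph;
\item[(c)] cut the closed surface along vertex-disjoint simple cycles of length $O(\log g)$, and
close the resulting holes by new faces.
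\end{enumerate}

\begin{lemma}\label{le:moves}
Let $M$, $M'$ and $N$ be tame ribbon graphs with $o(P)$ vertices and edges, not necessarily
connected. If $M'$ arises from $M$ by one of these operations, then $X[M]\approx X[M']$. If $N$ has
no isolated vertices, then $X[M\sqcup N\sqcup\bar N]\approx X[M]$.
\end{lemma}
\begin{proof}
In case (a) the surfaces $S(M)$ and $S(M')$ are $O(1)$-bi-Lipschitz. In case (b) the surface $S(M)$
is obtained from $S(M')$ by gluing a small planar piece to the boundary of each merged face. The
other boundary circles of this piece are the faces of $M$ that were merged, so it can be absorbed.
In case (c) we first use (b) to double one edge of each cycle, which makes a hole in the
corresponding square. We then absorb an annular neighbourhood of each cycle containing that hole.
What remains is $S(M')$, up to bounded distortion.

For the last claim, double $S(N)$ along its boundary. Make a small hole at the midpoint of each arc
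in which the seam meets a vertex disc, and call the result $\Sigma$. We absorb pieces of
$S(M)\sqcup\Sigma$ in two ways. Absorbing thin annular neighbourhoods of the seam circles, which
contain the holes, leaves $S(M)\sqcup S(N)\sqcup S(\bar N)$. Absorbing the doubles of the vertex
discs leaves $S(M)$ and the doubles of the squares, which are tubes.
\end{proof}

We now reduce a tame graph to a point. This takes a number of rounds that grows with $g$, so the
distortions cannot simply be multiplied. Mirror images allow us to perform all rounds at the same
time.

\begin{proposition}\label{pr:trivial}
Let $M$ be a connected tame ribbon graph with $n$ edges, where $1\leq n\leq P/(\log g)^4$. Then
$X[M]\approx X^{\Delta}$.
\end{proposition}
\begin{proof}
To \emph{refine} a tame graph, first split its vertices into trees with valences at most $3$, and
then triangulate each face of length more than $3$ by a zigzag. These steps are inverse to (a) and
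(b). The result has valences at most $9$, faces of length at most $3$, and at most nine times as
many edges. Let $M_0$ be the refinement of $M$.

Suppose that $M_i$ is connected and refined, with genus $\gamma$ and $e\geq 1$ edges. We form
$M_{i+1}$ as follows.
\begin{enumerate}
\item If $\gamma\geq e/72$, take the handles of Lemma \ref{le:handles} and cut along a nonseparating
simple cycle in each. The graph stays connected, and its genus becomes
$\gamma'\leq(1-c/\log g)\gamma$. Otherwise do nothing and put $\gamma'=\gamma$. In either case there
are now at most $2e$ edges, hence at most $4e$ vertices and faces together.
\item Chop a spanning tree into trees with at least $144$ and at most $O(1)$ vertices, and contract
them. Then chop a spanning tree of the dual graph into trees with at least $144$ and at most
$O(\log g)$ vertices, and apply (b). A spanning tree with fewer than $144$ vertices is used whole.
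By Euler's formula at most $4e/144+2\gamma'$ edges remain.
\item Refine.
\end{enumerate}
All these graphs are tame, with constants independent of $i$, and $M_{i+1}$ has at most
$e/4+18\gamma'$ edges. Since $\gamma'\leq n/2$, every $M_i$ has at most $12n$ edges. There are
$O((\log g)^2)$ rounds in which we cut, and every other round at least halves the number of edges.
So $M_r$ is a single vertex for some $r=O((\log g)^3)$.

Put $N=M_1\sqcup\cdots\sqcup M_{r-1}$. It has $O(n(\log g)^3)=o(P)$ edges. Then
$$
X[M]\approx X[M_0]\approx X[M_0\sqcup N\sqcup\bar N]
\approx X[N\sqcup M_r\sqcup\bar N]\approx X[M_r]\approx X^{\Delta}.
$$
In the third step we replace $M_i$ by $M_{i+1}$ for all $0\leq i<r$ at once and leave $\bar N$ alone.
This takes five operations on the disjoint union. In the last step we absorb a disc.
\end{proof}

\section{A Family Carrying the Stable Homology}
Let $2\leq h\leq g$, and let $B$ be the moduli space of curves of genus $h$ with a marked point and a
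tangent ray at it. It is a classifying space for the mapping class group of a surface of genus $h$
with one boundary circle.

By Strebel's theorem, see \cite{Str,Kon}, $B$ is homeomorphic to the space of metric ribbon graphs of
genus $h$, up to scale, with valences at least $3$, one face, and a point on the boundary cycle. The
curve over $t\in B$ is obtained by gluing a half-infinite flat cylinder to the graph $G_t$. This
cylinder is a punctured disc $0<|z|<1$. The coordinate $z$ is fixed by the tangent ray and varies
continuously with $t$.

Let $B'\subset B$ be the set where every cycle of $G_t$ contains an edge of maximal length in $G_t$.

\begin{lemma}\label{le:spine}
The map $H_*(B')\to H_*(B)$ is surjective.
\end{lemma}
\begin{proof}
Normalize the total length to be $1$. On a compact subset of $B$ there is a $\theta_0>0$ such that
every cycle has an edge of length at least $\theta_0$. Replace each edge length $l$ by
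$\min(l,\theta)$, and let $\theta$ decrease from $1$ to $\theta_0$, carrying the boundary point along
linearly. This moves the compact set into $B'$.
\end{proof}

The \emph{cap} is the rectangle $[0,h]\times[0,1]$ with a square hole of side $1/3$ at the centre of
each unit square. Remove the disc $|z|<e^{-\pi/(2h)}$ from the curve over $t$ and glue in the cap,
proportionally to arc length and with a fixed corner on the positive real axis. We obtain a surface
$S_t$ of genus $h$ with $h$ boundary circles.

\begin{lemma}\label{le:model}
Let $t\in B'$ and $h=o(P)$. There is an $O(1)$-quasiconformal homeomorphism from $S_t$ to a piecewise
flat surface $S'$, which is $O(1)$-bi-Lipschitz on the boundary, such that $X[S']\approx X[M]$ for a
connected tame ribbon graph $M$ with $O(h)$ edges.
\end{lemma}
\begin{proof}
Scale $G_t$ so that its longest edges have length $1$, and take a spanning tree containing all shorter
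edges. The other $2h$ edges have length $1$, and there are fewer than $6h$ edges in all. So the part of
the cylinder that we kept has circumference between $4h$ and $12h$, and height between $1$ and $3$.

For each edge outside the tree take the rectangle formed by the vertical segments through its middle
half. Let $V$ be the union of the cap and these $2h$ rectangles. Then $V$ is $O(1)$-bi-Lipschitz to a
surface with bounded valences made of $O(h)$ equilateral triangles, some of which have a hole. Every
triangle is within bounded distance of a hole.

The closure $U$ of $S_t\setminus V$ is a disc. Its sides have length at least $1/2$ and meet at right
angles, and its boundary has an embedded collar of width $1/8$ without cone points. After a bounded
distortion we may assume that this collar is ${\mathbb R}/\ell{\mathbb Z}\times[0,1]$, with
$\ell\asymp h$ and $\ell\geq 2$. Let $f$ map $U$ conformally onto the closed unit disc, sending a point
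outside the collar to $0$. By reflection and Koebe's distortion theorem $|f''/f'|\leq 4$ on
$\partial U$. So $\rho=|f'|\circ f^{-1}$ is a $4$-Lipschitz function on the unit circle, with
$\int d\theta/\rho=\ell$.

Starting with the whole circle, bisect an arc $I$ as long as $|I|>\min_I\rho$. On a terminal arc we have
$|I|\leq\rho\leq 10|I|$. Hence there are at most $10\ell$ terminal arcs, and adjacent ones have
comparable lengths. To each arc $I$ of the construction attach the box
$$
\{re^{i\theta}:\ \theta\in I,\ 0\leq 1-r\leq|I|/2\pi\}.
$$
The \emph{tile} of $I$ is this box if $I$ is terminal, and otherwise the box minus the boxes of the two
halves of $I$. The $O(h)$ tiles cover the disc. Each is, after rescaling, uniformly bi-Lipschitz to a
square, and tiles that touch have comparable size. So we can subdivide them compatibly into boundedly
many triangles each, with bounded valences. This gives an $O(1)$-quasiconformal map from $U$ to an
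equilateral surface, which is $O(1)$-bi-Lipschitz on $\partial U$.

Link the tile of each bisected arc to the tile of one of its halves, choosing a half that contains at
most half of its terminal arcs. This partitions the tiles into chains of length $O(\log h)$, each ending
at $\partial U$.

The triangulations of $U$ and $V$ are glued by an $O(1)$-bi-Lipschitz map of their common circle. We
insert one layer of triangles to interpolate between them, at bounded distortion, and call the result
$S'$. Partition the triangles of $V$ and of this layer into connected sets of bounded size, each
containing a hole. Attach each chain of tiles to a set adjacent to its terminal tile. A set receives
boundedly many chains. So the dual graph is covered by disjoint trees with $O(\log g)$ vertices, each
containing at least one and at most $O(1)$ holes.

Let $M$ consist of the edges of the triangulation that these trees do not cross. It is connected and
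tame, has $O(h)$ edges, and has one face for each tree. In each face we absorb a slightly smaller disc
containing its holes. What remains is $S(M)$, up to bounded distortion.
\end{proof}

\section{Multiplicities}\label{sec:mult}

\begin{theorem}\label{th:mult}
There are absolute constants $C$ and $g_0$ such that the following holds for $g\geq g_0$. If $F_0\neq 0$
is a section of $\lambda^a$ on $\bM_g$, with $a>0$, and $Z\subset M_g$ is an irreducible closed
subvariety of codimension $k$, with $1\leq k\leq g/(\log g)^C$, then
$$
\mult_ZF_0\leq a\,k\,(\log g)^C .
$$
\end{theorem}
\begin{proof}
Take $F$, $p$ and $X$ from Proposition \ref{pr:base}. Put $h=7k$ and $P=\lceil k(\log g)^5\rceil$. If $C$
is large enough, Lemma \ref{le:link} provides $P$ handles. For $t\in B$ form $X[S_t]$, with the same
assignment, pieces $R_i$ and gluings for all $t$. Give the outer triangles the conformal structure that
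they have in $X$, and keep the conformal structure of the flat metric elsewhere. This defines a continuous
family of Riemann surfaces, hence a map $\Phi:B\to M_g$.

On mapping class groups $\Phi$ is extension by the identity from a subsurface of genus $h$ with one
boundary circle. By Harer's stability theorem \cite{Har} this induces an isomorphism on rational homology
in degree $j$ when $h\geq 3j+1$, in particular for $j=2k$. By Lemma \ref{le:spine} and Proposition
\ref{pr:class} there is then a cycle in $B'$ whose image pairs nontrivially with the class of $Z$. That
class vanishes on $M_g\setminus Z$. So $Y=\Phi(t)$ lies in $Z$ for some $t\in B'$.

The map $S_t\to S'$ of Lemma \ref{le:model} extends over the pieces $R_i$ by Lemma \ref{le:planar}, and by
the identity over the tubes and outer triangles. Proposition \ref{pr:trivial} gives
$X[S']\approx X^{\Delta}$. On the outer triangles the structures of $X$ and $X^{\Delta}$ differ by a
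bounded dilatation. Composing, we get an $\tO(1)$-quasiconformal homeomorphism $X\to Y$. It is the identity,
hence conformal, outside a union $\Omega$ of $\tO(k)$ triangles of $X$. Thus $\beta(\Omega)=\tO(k)$, and
Lemma \ref{le:jensen} yields
$$
p\,\mult_ZF_0\leq\mult_YF\leq 2ap\cdot\tO(k). \qedhere
$$
\end{proof}

\section{Slopes}

\begin{theorem}\label{th:slope}
There is an absolute constant $C$ such that for all $g\geq 3$ and $k\geq 1$
$$
s(g)\leq\sigma_k(g)\leq s(g)+\frac{k\,(\log g)^C}{g}\, .
$$
\end{theorem}
\begin{proof}
The first inequality is clear. Let $C'$ and $g_0$ be the constants of Theorem \ref{th:mult}. Since
$\sigma_k(g)\leq 11$, by taking $C$ large we may assume that $g\geq g_0$ and $k\leq g/(\log g)^{C'}$.

Let $D$ be an effective divisor of class $a\lambda-b\delta$ with $a,b>0$. Then $D+b\delta$ is the divisor of
a section of $\lambda^a$. By Theorem \ref{th:mult} every subvariety of $M_g$ of codimension at most $k$
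contains a point where $D$ has multiplicity at most $\mu=ak(\log g)^{C'}$. By Proposition \ref{pr:diff}, for
rational $\tau>\mu/(g-1)$ the locus $\BB(D+\tau\kappa)$ contains no such subvariety. Therefore
$$
\sigma_k(g)\leq\frac{a+12\tau}{b+\tau}\leq\frac ab\Bigl(1+\frac{12\tau}{a}\Bigr).
$$
Let $\tau$ tend to $\mu/(g-1)$ and $a/b$ to $s(g)\leq 11$, and enlarge $C$.
\end{proof}

\begin{corollary}
As $g\to\infty$ we have $\sigma_k(g)=(1+o(1))\,s(g)\asymp(\log g)^{-2}$, uniformly for
$1\leq k\leq g/(\log g)^{C+3}$. For $k\geq g-2$ we have $\sigma_k(g)\geq 8+4/g$.
\end{corollary}
\begin{proof}
The first statement follows from Theorem \ref{th:slope} and the estimate $s(g)\asymp(\log g)^{-2}$ of
\cite{BG}. The hyperelliptic locus has codimension $g-2$ and is swept out by complete curves in $\bM_g$ with
$\deg\delta/\deg\lambda=8+4/g$, see \cite{CH}. So it lies in $\BB(s\lambda-\delta)$ for $s<8+4/g$.
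\end{proof}

\begin{remark}
For $k=1$ the logarithms can be dropped. We have ${\rm Pic}(M_g)={\mathbb Z}\lambda$ by \cite{AC}, and every
prime divisor is a positive multiple of $\lambda$. So a section of $\lambda^a$ has multiplicity at most $a$
along it. The proof of Theorem \ref{th:slope} with $\mu=a$ gives, for all $g\geq 3$,
$$
\sigma(g)\leq\frac{(g+11)\,s(g)}{g-1+s(g)}\leq s(g)+\frac{36}{g-1}\, .
$$
We do not know whether $\sigma_k(g)\leq s(g)+O(k/g)$ holds for all $k$. This would imply that $\sigma_k(g)$
tends to zero whenever $k=o(g)$.
\end{remark}

\end{document}
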